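# Decay of correlation for edge colorings when $q\ge 2\Delta-1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the threshold for weak spatial mixing of uniform proper $q$-edge colorings on graphs of large maximum degree $\Delta$. The influence of a worst-case boundary condition decays exponentially on all simple graphs of maximum degree $\Delta$ if and only if $q\ge 2\Delta-1$. In particular, this is the exact threshold for uniqueness of the Gibbs measure. The threshold was previously known only on trees, and the known bound for general graphs was $q\ge3\Delta$. We also show that $q\ge 2\Delta+8$ suffices for every $\Delta$.

## 1 Introduction

Proper edge colorings are a standard test case for the relation between decay of correlation and efficient sampling. On graphs of maximum degree $\Delta$, the Glauber dynamics was shown to mix rapidly for $q\ge(2+o(1))\Delta$ [WZZ24], then for $q\ge2\Delta+3$ [Haq26], and then for $q\ge 2\Delta$ [Miz26]. These are spectral results. On graphs of exponential growth they do not imply that an adversarial boundary condition is forgotten.

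Chen, Wang, Zhang and Zhang [CWZZ25] settled this question on trees, where weak spatial mixing holds exactly when $q\ge2\Delta-1$. For general graphs they proved coupling independence when $q\ge3\Delta$, which gives spatial mixing through zero-freeness [SS26, Reg23]. We know of no better bound. Our main result is that, for large degree, no graph is worse than a tree.

**Theorem 1 (Informal).** For all sufficiently large $\Delta$, uniform $q$-edge colorings have exponential weak spatial mixing on all simple graphs of maximum degree $\Delta$ if and only if $q\ge2\Delta-1$.

The theorem concerns the joint distribution of an arbitrary set of edges. Hence for $q\ge2\Delta-1$ every infinite graph of maximum degree $\Delta$ has a unique Gibbs measure.

The line graph has maximum degree $D=2\Delta-2$, so the threshold is $D+1$, as for vertex colorings of regular trees [Jon02]. Whether trees are the worst case for uniqueness of vertex colorings is a long-standing question (see [BW02]). Theorem 1 answers it for line graphs of large degree.

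For arbitrary degree we lose at most nine colors.

**Theorem 2 (Informal).** For every $\Delta$, the same conclusion holds whenever $q\ge 2\Delta+8$.

In [CWZZ25] it is conjectured that *strong* spatial mixing holds for $q\ge2\Delta+\gamma$, with $\gamma$ a constant. Our results prove the weak form of this conjecture, with the optimal constant for large $\Delta$. They fall short of the strong form, because our lower bounds on list sizes need the pinned edges to be far away. The exact threshold for small $\Delta$ also remains open.

### 1.1 Technical contribution

**Deleting edges instead of changing the boundary.** We never interpolate between two boundary conditions. We disconnect the observed edges from the boundary by deleting an intermediate cut, and restore the cut in random order. (Random orders serve a similar purpose in [CLMM23].) All the analysis then takes place far from the boundary, where Kempe paths can be flipped.

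**A recursion that telescopes.** We measure the response of the set of missing colors at a vertex in a $\chi^2$ norm. Haqi's Bochner identity for line graphs [Haq26], which builds on [BCDP06, CL26], contains a nonnegative term that is not needed for the spectral gap. Keeping it gives a recursion with constant about $1/4$.

The recursion pins edges as it proceeds, but its normalizing factors telescope to a ratio of partition functions without these pinnings. A typical edge has about $\Delta/2$ available colors, so the contraction per step is about $\Delta/(4\cdot\Delta/2)=1/2$.

**Reaching the threshold.** At $q=2\Delta-1$ the Glauber dynamics can be frozen, and the Bochner inequality has negative terms. Mizgerd's three-color inequality [Miz26] gives a second recursion, which loses a polynomial factor but always applies. We show that it is rarely needed. This uses concentration of list sizes under every pinning, and a joint tail bound for short lists.

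### 1.2 Organization of the paper

Section 2 contains preliminaries, and Section 3 sets up the recursion. Section 4 proves Theorem 2. Section 5 proves Theorem 1, using two estimates on list sizes from Section 6. Appendix A derives the Poincaré inequality that we use.

## 2 Preliminaries

Graphs are simple and have maximum degree at most $\Delta$. Unless stated otherwise, $q\ge2\Delta-1$. The distance between two edges is the least distance between their endpoints. Logarithms are natural.

### 2.1 Edge coloring instances

An *instance* $I$ is a finite graph together with a proper coloring of some of its edges, which are called *pinned*. Let $Z(I)$ be the number of proper extensions and $\mu_I$ the uniform distribution on them.

For a set $D$ of unpinned edges, $I-D$ is obtained by deleting $D$. Colorings extend greedily, so
$$Z(I-D)\le Z(I)\le q^{|D|}Z(I-D).\tag{1}$$

Let $X_v$ be the set of colors missing at $v$, and put $N(u,v)=|X_u\cap X_v|$. An unpinned edge $e=uv$ has $\ell_e=N(u,v)+1$ *available* colors, including its own. Thus
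$$\frac{Z(I-e)}{Z(I)}=\mathbf E_I\frac1{\ell_e},\qquad \frac{Z(I)}{Z(I-e)}=\mathbf E_{I-e}N(u,v).\tag{2}$$

A *Kempe path* is a pair of colors together with a path component, with at least one edge, of the subgraph formed by these colors. *Flipping* it exchanges the two colors on the path. This changes $X_v$ only at the two ends. Recoloring a single edge is a special case.

We write $\mathcal P(\sigma)$ for the set of Kempe paths of $\sigma$ with no pinned edge, and $\sigma^P$ for the result of flipping $P$.

### 2.2 Correlation decay

**Definition 3.** *Weak spatial mixing* holds for $(q,\Delta)$ if there are $C,\delta>0$ with the following property. For every finite graph, all disjoint edge sets $S,\Lambda$, and all proper colorings $\tau,\tau'$ of $\Lambda$,
$$\|\mu^\tau_S-\mu^{\tau'}_S\|_{\rm TV}\le C|S|(1-\delta)^{\operatorname{dist}(S,\Lambda)}.$$
Here $\mu_S^\tau$ is the marginal on $S$ when $\tau$ is pinned.

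Applying this to larger and larger balls gives uniqueness of the Gibbs measure on infinite graphs.

### 2.3 Two functional inequalities

Put $\nabla_{e,c}g(\sigma)=g(\sigma^{e\leftarrow c})-g(\sigma)$ if $e$ is unpinned and $c$ is available to it. Otherwise put $\nabla_{e,c}g(\sigma)=0$. The operator $\mathcal L=-\sum_{e,c}\nabla_{e,c}$ is self-adjoint and positive semidefinite on $L^2(\mu_I)$, and
$$\langle g,\mathcal Lg'\rangle=\tfrac12\mathbf E\sum_{e,c}\nabla_{e,c}g\,\nabla_{e,c}g'=\sum_e\mathbf E\big[\ell_e\operatorname{Cov}_e(g,g')\big].$$
Here $\operatorname{Cov}_e$ and $\operatorname{Var}_e$ are conditional on all edges other than $e$. Such sums always run over unpinned edges.

**Lemma 4** ([Haq26, Section 3]). In every instance,
$$\|\mathcal Lg\|^2\ge\sum_e\mathbf E\big[\ell_e(\ell_e-4)\operatorname{Var}_eg\big]+\mathbf E\sum_{v,c}\Big(\sum_{e\ni v}\nabla_{e,c}g\Big)^2 .$$

The next inequality follows from [Miz26] and is derived in Appendix A. It is used only for Theorem 1.

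**Lemma 5.** If $q\ge3$, then in every instance
$$\operatorname{Var}g\le\frac12\mathbf E\sum_{P\in\mathcal P(\sigma)}\frac{(g(\sigma^P)-g(\sigma))^2}{|P|}.$$

A Poincaré inequality implies exponential concentration [AS94]. If $\sum_{P}(g(\sigma^P)-g(\sigma))^2\le s^2$ for every $\sigma$, then
$$\mu_I(|g-\mathbf Eg|\ge t)\le Ce^{-ct/s}\tag{3}$$
with absolute constants $C,c>0$.

## 3 Recursion and marginals

### 3.1 Reduction to a variance bound

A *statistic* is a real function $F$ on $([q]\cup\{0\})^E$. Deleted edges carry the symbol $0$, called a *blank*. Let $\kappa_e$ be the largest change in $F$ caused by altering the symbol on $e$, and put $\operatorname{osc}F=\max F-\min F$.

**Proposition 6.** Suppose there are $C,K\ge1$ and $\theta\in(0,1)$ such that
$$\operatorname{Var}_I\big(\mathbf E_I[F\mid\sigma_S]\big)\le C|S|\big(\theta^r+\theta^n(\operatorname{osc}F)^2\big)\tag{4}$$
whenever $n\ge1$, $r\ge0$, and the following hold:

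- $S$ is at distance at least $Kn$ from all pinned edges.
- $\kappa_e\le1$ for all $e$, and $\kappa_e=0$ when $\operatorname{dist}(e,S)\le r$.

Then weak spatial mixing holds.

*Proof.* We may assume that $R=\operatorname{dist}(S,\Lambda)$ is large. Fix $\varepsilon\in(0,\frac12)$ with $\theta q^{2\varepsilon}<1$. Set $n=\lfloor R/K\rfloor$ and $r=\lfloor\varepsilon n\rfloor$.

Consider the edges joining vertices at distances $r+2$ and $r+3$ from $S$. There are $M\le2|S|q^{r+3}$ of them. Once they are deleted, the law of $\sigma_S$ does not depend on $\tau$. Restore them in uniformly random order.

Let $I$ be an intermediate instance with $j$ edges still absent, and let $\varphi$ be the indicator of an event on $S$. Restoring $uv$ changes $\mathbf E\varphi$ by $\operatorname{Cov}_I(\varphi,N(u,v))/\mathbf E_IN(u,v)$. So the expected change in the next step is $(q/j)\operatorname{Cov}_I(\varphi,F)$, where
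$$F=\frac1q\sum_{uv\text{ absent}}\frac{N(u,v)}{\mathbf E_IN(u,v)} .$$
The denominators are at least $1$, and an edge meets at most $q$ absent edges. Hence $F$ satisfies the hypotheses, with $\operatorname{osc}F\le M$. Summing over $j$, the total change is at most
$$q(1+\log M)\sqrt{C|S|(\theta^r+\theta^nM^2)}\le C'|S|^2(1-\delta')^R$$
for some constants $C',\delta'>0$.

Apply this to both $\tau$ and $\tau'$. Total variation distance is at most $1$, so taking the square root of the bound gives Definition 3. ∎

### 3.2 The response at a vertex

Fix a statistic $F$. For a vertex $v$ let $x(c)=\mu_I(c\in X_v)$. When $x(c)>0$, put $h(c)=\mathbf E_I[F\mid c\in X_v]-\mathbf E_IF$. The *response* at $v$ is
$$\mathcal B(I,v)=\sum_cx(c)h(c)^2=\max_t\operatorname{Cov}_I(F,Y_t)^2,\qquad Y_t=\sum_{c\in X_v}t_c .$$
The maximum is over *normalized* $t$, meaning that $\sum_c x(c)t_c^2\le1$ and $t_c=0$ when $x(c)=0$. Clearly $\mathcal B(I,v)\le q(\operatorname{osc}F)^2$.

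For a vertex set $U$, let $E_U$ be the set of unpinned edges meeting $U$. Let $\omega$ be a coloring of $E_U$, possibly with blanks, that is proper together with the pinning. Form the instance $I[\omega]$ by deleting the blank edges and pinning the other edges of $E_U$. Put
$$\Phi_U(\omega)=\mathbf E_{I[\omega]}F.$$
On colorings without blanks, $\Phi_U=\mathbf E_I[F\mid\sigma_{E_U}]$.

For $f\in E_U$, fix an endpoint $w_f$ such that the other endpoint lies in $U$. Suppose $f$ is blank in $\omega$ and $\omega^{f\leftarrow c}$ is proper. Giving $f$ the color $c$ amounts to conditioning $\mu_{I[\omega]}$ on $c\in X_{w_f}$. Therefore
$$|\Phi_U(\omega^{f\leftarrow c})-\Phi_U(\omega)|\le|h(c)|+\kappa_f,\tag{5}$$
where $h$ refers to $(I[\omega],w_f)$.

A *transition* for $U$ is a pair $(D,f)$ with $f\in E_U$, where $D=\{f\}$, or $D=\{f,f'\}$ for an adjacent edge $f'\in E_U$. To *perform* it, sample from $\mu_{I-D}$, let $\omega$ be the restriction to $E_U$, and pass to $(I[\omega],w_f)$.

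Let $\beta(D,f)$ be the expected value of $\mathcal B(I[\omega],w_f)$ after this transition. We abbreviate $\beta(f)=\beta(\{f\},f)$.

**Lemma 7.**

1. For $f\in E_U$,
$$\mathbf E_I\operatorname{Var}_f\Phi_U\le1.01\,\frac{Z(I-f)}{Z(I)}\big(\beta(f)+100q\kappa_f^2\big).$$
2. If $t$ is normalized and $\|\mathcal Lg\|^2\le\langle\mathcal Lg,Y_t\rangle$, then
$$\sum_e\mathbf E[\ell_e(\ell_e-4)\operatorname{Var}_eg]\le\tfrac14 .$$

*Proof.* For part 1, note that $Z(I)\,\mathbf E_I\operatorname{Var}_f\Phi_U$ is the sum of $\ell_f\operatorname{Var}_f\Phi_U$ over the colorings of $I-f$. By (5), each term is at most $\sum_{c\in X_{w_f}}(|h(c)|+\kappa_f)^2$. Group the colorings by their restriction $\omega$ to $E_U$, and use $(|h|+\kappa)^2\le1.01h^2+101\kappa^2$.

For part 2, put $s_c=\sum_{e\ni v}\nabla_{e,c}g$, which vanishes unless $c\in X_v$. Recoloring an edge $e\ni v$ to $c$ changes $Y_t$ by $t_{\sigma_e}-t_c$. Pairing each recoloring with its reverse gives
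$$\langle\mathcal Lg,Y_t\rangle=-\mathbf E\sum_{c\in X_v}t_cs_c\le\mathbf E\sum_cs_c^2+\frac14 .$$
Now apply Lemma 4. ∎

### 3.3 Kempe paths

**Lemma 8.** Let $w$ be at distance at least $d$ from all pinned edges, and fix two colors. The probability that a Kempe path with these colors starts at $w$ and contains a pinned edge is at most $(\Delta/(\Delta+1))^{\lfloor d/2\rfloor}$.

*Proof.* Let $p_j$ be the probability that such a path starts at $w$ and has length at least $j$.

Suppose $1\le j<d$ and the length is at least $j+2$. Edge number $j+1$ is unpinned and has two neighbors of the same color, so it can take a third color. After this recoloring the path has length exactly $j$. The map is at most $\Delta$-to-one.

Hence $p_{j+2}\le\Delta(p_j-p_{j+2})$, that is, $p_{j+2}\le\frac{\Delta}{\Delta+1}p_j$. A path containing a pinned edge has length at least $d+1$. ∎

A *candidate* for $(v,w)$ is a pair $(a,b)$ with $a\in X_v\setminus X_w$ and $b\in X_w\setminus X_v$. Its path is the Kempe path with colors $a,b$ starting at $w$. The candidate is *linked* if this path ends at $v$. Let $J(v,w)$ be the number of linked candidates.

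We use two switchings on paths without pinned edges.

- **(A)** Flip the path of an unlinked candidate. Afterwards $a\in X_v\cap X_w$ and $b\notin X_v\cup X_w$.
- **(B)** Recolor the first edge $wu$ of the path of a linked candidate. This leaves $X_v$ unchanged, and the $(a,b)$-path from $v$ now ends at $u$.

In both cases the new coloring and $(a,b)$ determine the old coloring. For (B) this uses that the graph is simple.

## 4 Weak spatial mixing when $q\ge2\Delta+8$

In this section we prove the formal version of Theorem 2.

**Theorem 9.** Weak spatial mixing holds for all $(q,\Delta)$ with $q\ge2\Delta+8$.

Here $\ell_e\ge10$ always, so $\ell_e^2\le\frac53\ell_e(\ell_e-4)$. Single-edge recolorings connect all colorings when $q\ge 2\Delta$, so $\mathcal L$ is invertible on functions of mean zero.

**Lemma 10.** There is $d_0=d_0(q)$ such that $Z(I)\ge0.44\Delta\,Z(I-e)$ for every edge $e$ at distance at least $d_0$ from all pinned edges.

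*Proof.* Let $e=vw$, work in $I-e$, and write $N=N(v,w)$. The numbers $k=|X_v|$ and $k'=|X_w|$ are deterministic and exceed $q/2$. There are $(k-N)(k'-N)$ candidates, and we bound their expected number in three groups.

- By Lemma 8, for suitable $d_0$, those whose path contains a pinned edge contribute at most $1$.
- By (A), the other unlinked candidates contribute at most $\mathbf E[N(q-k-k'+N)]$.
- Each remaining linked candidate admits at least $9$ switchings (B), each ending with $a\in X_v$ and $b\notin X_v$. These candidates contribute at most $q^2/36$.

Rearranging gives $kk'-q\,\mathbf EN\le q^2/36+1$. Hence $\mathbf EN\ge2q/9-1/q\ge4\Delta/9$, and (2) finishes the proof. ∎

*Proof of Theorem 9.* Let $t$ be normalized at $v$, and solve $\mathcal Lg=Y_t-\mathbf EY_t$. With $\Phi=\Phi_{\{v\}}$, Cauchy–Schwarz and Lemma 7(2) give
$$\begin{aligned}\operatorname{Cov}(F,Y_t)^2=\langle\Phi,\mathcal Lg\rangle^2&\le\sum_e\mathbf E[\ell_e^2\operatorname{Var}_eg]\cdot\sum_{f\ni v}\mathbf E\operatorname{Var}_f\Phi\\&\le\frac5{12}\sum_{f\ni v}\mathbf E\operatorname{Var}_f\Phi .\end{aligned}$$
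By Lemma 7(1),
$$Z(I)\mathcal B(I,v)\le0.43\sum_{f\ni v}\sum_\omega Z(I[\omega])\big(\mathcal B(I[\omega],w_f)+100q\kappa_f^2\big).\tag{6}$$
Here $\omega$ ranges over the colorings of $E_{\{v\}}$ whose only blank is $f$.

Let $U$ be the set of endpoints of edges in $S$. Solving $\mathcal Lg=\Phi_U-\mathbf E\Phi_U$ and using Lemma 4 gives, in the same way,
$$\operatorname{Var}\Phi_U\le\tfrac53\sum_{f\in E_U}\mathbf E\operatorname{Var}_f\Phi_U.$$
Apply Lemma 7(1), and then apply (6) $n-1$ times.

This produces a sum over walks $f_0,f_1,\dots$ with $f_0\in E_U$. For a fixed walk $f_0,\dots,f_i$, the weights $Z(I[\omega])$ sum, over all colors pinned along the way, to $Z(I-\{f_0,\dots,f_i\})$. If $K=d_0+2$, Lemma 10 bounds this by $(0.44\Delta)^{-i-1}Z(I)$.

There are at most $2|S|\Delta^{i+1}$ such walks, and $\kappa_{f_i}=0$ for $i\le r$. Bound the final responses by $q(\operatorname{osc}F)^2$. Since $S\subseteq E_U$, we obtain (4) with $\theta=43/44$. ∎

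## 5 Tight bound for weak spatial mixing

The following is the formal version of Theorem 1.

**Theorem 11.** There is an absolute constant $q_0$ such that, for $q\ge q_0$, weak spatial mixing holds for $(q,\Delta)$ if and only if $q\ge2\Delta-1$.

Necessity follows from the frozen trees of [CWZZ25]. Suppose $q\le2\Delta-2$, and split $[q]$ into sets $C_0,C_1$ of sizes $\lceil q/2\rceil$ and $\lfloor q/2\rfloor$. Take a tree in which each internal vertex at depth $i$ has $|C_{i\bmod2}|$ children.

If the last level of edges is pinned to use the corresponding set, then every level must use its corresponding set. Permuting the colors in the pinning therefore changes the set of colors at the root, at any depth.

For sufficiency we may take $\Delta=\lfloor(q+1)/2\rfloor$. From now on $q$ is large, and asymptotic notation is uniform over instances. The next two lemmas are proved in Section 6.

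**Lemma 12.** For every instance and every unpinned edge $vw$,
$$\mu_I\big(|N(v,w)-\mathbf EN(v,w)|>\Delta/200\big)\le\exp(-q^{1/3}).$$

**Lemma 13.** Let $v_1,w_1,\dots,v_m,w_m$ be distinct vertices, each at distance at least $q^2m$ from all pinned edges. Then
$$\mu_I\big(N(v_j,w_j)\le0.35\Delta\text{ for all }j\big)\le\exp(-mq^{1/3}).$$

We only consider responses at vertices $v$ that have just lost an edge, so $\deg v\le\Delta-1$. Every unpinned edge at such a vertex has $\ell_e\ge2$. Recoloring the edge that carries a color $c$ shows that
$$x(c)>0\ \Longrightarrow\ x(c)\ge1/\Delta.\tag{7}$$

### 5.1 A recursion that always applies

We route each flip through changes of single edges, as in the canonical path method [JS89].

Let $P=(e_1,\dots,e_j)\in\mathcal P(\sigma)$ have color pair $\alpha$. Choose a *spare* symbol $c_i$ for each $e_i$. It is either a blank, or a color outside $\alpha$ that is available to $e_i$ in $\sigma$ and differs from $c_{i-1}$.

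Give $e_1$ its spare. Then, for $i=1,\dots,j$, give $e_{i+1}$ its spare (if $i<j$) and give $e_i$ its flipped color. This reaches $\sigma^P$ in $2j$ steps, and every intermediate assignment is proper apart from blanks. By Lemma 5 and Cauchy–Schwarz, for every statistic $g$,
$$\operatorname{Var}g\le\frac1{Z(I)}\sum_{\sigma}\sum_{P\in\mathcal P(\sigma)}\ \sum_{\text{steps }\{\xi,\xi'\}}(g(\xi)-g(\xi'))^2 .\tag{8}$$

Each pair $\{\xi,\xi'\}$ occurs at most $q^5$ times in (8). Indeed, $(\sigma,P)$ is recovered from the following $O(q^3)$ choices:

- the direction of the step, and the pair $\alpha$;
- the at most two edges carrying spares, which are among the changed edge and one neighbor, and their original colors;
- the endpoint of these edges at which the already flipped segment ends.

The flipped segment is the whole $\alpha$-component at that endpoint, so it can be flipped back.

**Lemma 14.** For every vertex set $U$,
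$$\operatorname{Var}_I\Phi_U\le q^8\sum_{(D,f)}\big(\beta(D,f)+\kappa_f^2\big),$$
where the sum is over the transitions for $U$. There are at most $q^2|U|$ of them.

*Proof.* Apply (8) to $\Phi_U$ with every spare blank. A step joins $\xi$ to $\xi^{f\leftarrow c}$, where $\xi$ is a coloring of $I-D'$, and $D'\ni f$ consists of one edge or two adjacent edges. The step contributes only if $f\in E_U$.

Let $\omega$ be the restriction of $\xi$ to $E_U$. By (5) and (7), the sum over $c$ is at most $2q(\mathcal B(I[\omega],w_f)+\kappa_f^2)$.

Put $D=D'\cap E_U$. Each transition $(D,f)$ arises from at most $q$ sets $D'$. Every coloring of $I-D'$ extends to one of $I-D$, and $Z(I-D)\le Z(I)$. So the total factor is at most $q^5\cdot2q\cdot q\le q^8$. ∎

### 5.2 Contraction when nearby lists are long

Let $\rho=\lceil\log^2q\rceil$. Call $(I,v)$ *good* if $\mathbf E_IN(u,w)\ge0.34\Delta$ for every unpinned edge $uw$ within distance $\rho$ of $v$. Otherwise it is *bad*, and we fix a violating edge as its *witness*.

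**Lemma 15.** If $(I,v)$ is good, then, with transitions for $U=\{v\}$,
$$\mathcal B(I,v)\le\frac{0.85}\Delta\sum_{f\ni v}\big(\beta(f)+q^2\kappa_f^2\big)+q^{-3}\sum_{(D,f)}\big(\beta(D,f)+\kappa_f^2\big).$$

*Proof.* Let $t$ be normalized, so that $|t_c|\le\sqrt\Delta$ by (7). Put
$$T=\frac{100\log q}{q},\qquad\psi_s=e^{-s\mathcal L}Y_t,\qquad g=\int_0^T\psi_s\,ds .$$
Then $Y_t=\mathcal Lg+\psi_T$. We estimate the two terms separately.

*Short lists are negligible.* Run the dynamics on arbitrary assignments, including improper ones and blanks. At rate one for each $(e,c)$, give $e$ the color $c$ if no adjacent edge has it. This extends each $\psi_s$ to a statistic. Let $\delta_e$ be the largest change of any $\psi_s$, $s\le T$, caused by altering the symbol on $e$.

Couple two copies by using the same proposals. An edge becomes a disagreement at rate at most twice its number of disagreeing neighbors. Hence
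$$\delta_e\le2\sqrt\Delta\sum_{f\ni v}(e^{2TA})_{fe},$$
where $A$ is the adjacency matrix of the line graph. Its row sums are at most $q$, so
$$\sum_e2^{\operatorname{dist}(v,e)}\delta_e\le2\Delta^{3/2}e^{4qT}=q^{O(1)}.$$

Call an unpinned edge *tight* if $\ell_e<\Delta/3$. For edges within distance $\rho-1$ of $v$, use goodness and Lemma 12. For the others, use the last display. This gives
$$\eta:=\sum_e\delta_e^2\,\mu_I(e\text{ or an adjacent edge is tight})=q^{-\omega(1)}.$$

*The term $\mathcal Lg$.* We have $\|\mathcal Lg\|^2\le\langle\mathcal Lg,Y_t\rangle$, because $0\preceq 1-e^{-T\mathcal L}\preceq1$. Also $\operatorname{Var}_eg\le\delta_e^2$. Lemma 7(2) therefore yields
$$\sum_e\mathbf E[\ell_e^2\operatorname{Var}_eg]\le\tfrac14+o(1)+O(q^2\eta)=\tfrac14+o(1).$$
For $f\ni v$, (2) and Lemma 12 give $Z(I-f)/Z(I)\le(3+o(1))/\Delta$. With $\Phi=\Phi_{\{v\}}$, Cauchy–Schwarz and Lemma 7(1) now give
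$$\langle\Phi,\mathcal Lg\rangle^2\le\frac{0.8}\Delta\sum_{f\ni v}\big(\beta(f)+q^2\kappa_f^2\big).\tag{9}$$

*The term $\psi_T$.* Let $\mathcal E(s)=\langle\psi_s,\mathcal L\psi_s\rangle$. Then $\mathcal E(0)\le q^3$, and by Lemma 4,
$$\mathcal E'(s)=-2\|\mathcal L\psi_s\|^2\le-\frac q4\mathcal E(s)+O(q^2\eta).$$
So $\mathcal E(T)\le2q^{-22}$.

Apply (8) to $\psi_T$. Use blank spares on tight edges and genuine colors on all other edges. Steps with no blank are single-edge recolorings, and they contribute at most $q^5\mathcal E(T)$.

Any other step changes an edge that is tight in $\sigma$ or adjacent to a tight edge. An edge lies on at most $q$ Kempe paths and changes twice in each routing, so these steps contribute at most $2q\eta$.

Thus $\operatorname{Var}\psi_T\le q^{-12}$, and Lemma 14 gives
$$\operatorname{Cov}(\Phi,\psi_T)^2\le q^{-4}\sum_{(D,f)}\big(\beta(D,f)+\kappa_f^2\big).\tag{10}$$

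Finally, $\operatorname{Cov}(F,Y_t)=\langle\Phi,\mathcal Lg\rangle+\operatorname{Cov}(\Phi,\psi_T)$. Combine (9) and (10) using $(y+z)^2\le1.02y^2+51z^2$. ∎

### 5.3 Proof of Theorem 11

We verify (4) with $K=2q^2$, by writing the two recursions as one random process.

**The process.** Let $U_0$ be the set of endpoints of edges in $S$. At step $0$, perform a uniformly random transition $(D_0,f_0)$ for $U_0$ in $I$, and call the result $(I_1,v_1)$. By Lemma 14,
$$\operatorname{Var}\big(\mathbf E_I[F\mid\sigma_S]\big)\le2|S|q^{10}\,\mathbf E\big[\mathcal B(I_1,v_1)+\kappa_{f_0}^2\big].$$

At step $i\ge1$, stop if $v_i$ has no unpinned edge, since its response is then zero. Otherwise there are two cases.

- If $(I_i,v_i)$ is good, set $U_i=\{v_i\}$ and $\theta_i=0.9$. Choose a transition with probability proportional to its total coefficient in Lemma 15. These coefficients sum to at most $0.9$.
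- If it is bad, let $U_i$ consist of $v_i$ and the endpoints of the witness, and set $\theta_i=q^{12}$. Choose a transition uniformly.

Perform the chosen transition $(D_i,f_i)$ to obtain $(I_{i+1},v_{i+1})$. In both cases,
$$\mathcal B(I_i,v_i)\le\theta_i\,\mathbf E\big[\mathcal B(I_{i+1},v_{i+1})+q^2\kappa_{f_i}^2\ \big|\ I_i,v_i\big].\tag{11}$$
In the bad case this follows from $\mathcal B(I_i,v_i)\le q\operatorname{Var}\Phi_{U_i}$ and Lemma 14.

The set $U_i$ lies within distance $i(\rho+2)$ of $S$. Put $\Theta_j=\theta_1\cdots\theta_j$, with $\Theta_j=0$ if the process stops at or before step $j$.

**Claim.** $\mathbf E\Theta_j\le2\cdot0.95^j$ for $0\le j<n$.

Given the claim, iterate (11) up to step $n-1$. We have $\kappa_{f_i}=0$ when $i(\rho+2)\le r$, and the final response is at most $q(\operatorname{osc}F)^2$. This gives (4) with $\theta=0.95^{1/(\rho+2)}$, and Proposition 6 proves the theorem.

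*Proof of the claim.* Let $j\ge1$. If fewer than $j/(300\log q)$ of the steps $1,\dots,j$ are bad, then
$$\Theta_j\le0.9^je^{13j/300}\le0.95^j.$$
Always $\Theta_j\le q^{12j}$. So it suffices to show that the remaining case has probability at most $q^{-13j}$.

After a bad step with witness $uw$, every edge at $u$ or $w$ is pinned or deleted. So $N(u,w)$ is fixed from then on, and later witnesses avoid $u$ and $w$. Call the step a *hit* if $N(u,w)\le0.35\Delta$, and a *miss* otherwise. In the remaining case there are at least $m=\lceil j/(600\log q)\rceil$ hits or at least $m$ misses.

*Misses.* Deleting $D_i$ from a coloring raises $N(u,w)$ by at most $2$. By (1), $\mu_{I_i-D_i}$ has density at most $q^2$ with respect to the corresponding marginal of $\mu_{I_i}$. By Lemma 12, each step is therefore a miss with conditional probability at most $q^2\exp(-q^{1/3})$. The probability of $m$ misses is at most
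$$2^jq^{2m}\exp(-mq^{1/3}).$$

*Hits.* Condition on $(D_0,f_0)$. Fix the witnesses and transitions of steps $1,\dots,j$, and a set of $m$ steps that are to be hits. There are at most $q^{2\rho j}$ such choices. Each determines which edges are pinned at each step.

Let $\omega_i$ be the colors pinned at step $i$. Let $Z_i(\omega)$ count the colorings of $I-(D_0\cup\dots\cup D_{i-1})$ that agree with $\omega$. The probability of making the fixed choices and pinning $\omega_0,\dots,\omega_j$ is at most
$$\prod_{i=0}^j\frac{Z_{i+1}(\omega_{\le i})}{Z_{i+1}(\omega_{<i})}\le q^{2j}\,\frac{Z_{j+1}(\omega_{\le j})}{Z_{j+1}(\emptyset)} .$$
Here we used $Z_{i+1}(\omega_{<i})\ge q^{-2}Z_i(\omega_{<i})$ and $Z_1(\emptyset)\ge Z_{j+1}(\emptyset)$, both from (1).

The last ratio is a probability in the single instance $I-(D_0\cup\dots\cup D_j)$, which has only the original pinning. The $m$ witnesses are vertex-disjoint and at distance at least $q^2n\ge q^2m$ from its pinned edges. By Lemma 13, the probability of $m$ hits is at most
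$$q^{2\rho j+2j}\exp(-mq^{1/3}).$$

Since $q^{1/3}/\log q\gg\log^3q$, the two bounds sum to at most $q^{-13j}$. ∎

## 6 Sizes of the lists

We keep the assumptions that $q$ is large and $q\in\{2\Delta-1,2\Delta\}$.

### 6.1 Concentration under an arbitrary pinning

Applying (3) directly to $N(v,w)$ is too weak. We first approximate $N(v,w)$ by a much smoother function.

A *star* is a collection of edges with lists, colored uniformly at random with distinct colors from their lists. Its *usage vector* $p\in[0,1]^q$ records the probability that each color is used. We need two facts about stars that admit a coloring.

**(S1)** Removing an edge changes $p$ by exactly $1$ in $\ell_1$ norm.

This is the usual alternating path argument. Take independent colorings $M$ with the edge $f$ and $M'$ without it, viewed as matchings between edges and colors. The alternating path from $f$ ends at a color used only by $M$. Exchanging $M$ and $M'$ along this path is a bijection on pairs. So it turns $M$ into a uniform coloring without $f$, which uses all but one of the colors of $M$.

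**(S2)** If $f$ always has at least $k$ available colors, then adding a color $c$ to its list changes $p$ by at most $2/k$ in $\ell_1$ norm.

Indeed, the new law is a mixture of the old law and the law in which $f$ has list $\{c\}$. The latter has weight at most $1/k$. By (S1), their usage vectors differ by at most $2$.

*Proof of Lemma 12.* Let $\varepsilon=1/3000$ and $k=\lceil\varepsilon\Delta\rceil$. Let $H_v$ be the set of unpinned edges at $v$ other than $vw$. Let $A_v$ be the set of colors not on pinned edges at $v$.

For $vu\in H_v$, let $L_{vu}$ be $A_v$ minus the colors on the edges at $u$ other than $uv$ and $uw$. Discard a fixed set of $\min(k,|H_v|)$ edges of $H_v$. Let $p_v$ be the usage vector of the remaining star with these lists, and put $y_v=\mathbf 1_{A_v}-p_v$.

Define $y_w$ symmetrically, and set $\Psi=\sum_c y_v(c)y_w(c)$. Neither vector depends on the unpinned edges at $v$ or $w$.

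*$N(v,w)$ is close to $\Psi$.* Condition on all edges outside $H_v$. The true list of $vu$ has size at least $|H_v|$, and it differs from $L_{vu}$ by the removal of at most two colors. After the discarding, every remaining edge always has at least $k$ available colors.

By (S1) and (S2), the conditional mean of $\mathbf 1_{X_v}$ is within $1+k+4\Delta/k\le2\varepsilon\Delta$ of $y_v$ in $\ell_1$ norm. Now reveal the edges of $H_v$ one at a time. By (S1), for $t\in[0,1]^q$ determined by the conditioning, the Doob martingale of $\sum_{c\in X_v}t_c$ has increments at most $2$.

Apply Azuma's inequality at $v$ with $t=\mathbf 1_{X_w}$, and at $w$ with $t=y_v$. This gives $|N(v,w)-\Psi|\le6\varepsilon\Delta$ except with probability $e^{-\Omega(q)}$. In particular, the two means differ by at most $7\varepsilon\Delta$.

*$\Psi$ is concentrated.* Flipping a path $P$ changes $L_{vu}$ or $L_{wu}$ only if $u$ is an end of $P$, or is next to $v$ or $w$ on $P$. There are at most six such vertices, and each list changes in at most two colors. By (S2), $\Psi$ changes by $O(1/k)$.

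Only paths through a neighbor of $v$ or $w$ matter, and there are at most $q^3$ of them. So (3) applies with $s=O(\sqrt q)$, and
$$\mu_I(|\Psi-\mathbf E\Psi|>\varepsilon\Delta)\le e^{-\Omega(\sqrt q)}.$$
Since $14\varepsilon<1/200$, the lemma follows. ∎

### 6.2 Short lists are jointly rare

*Proof of Lemma 13.* We apply random switchings that spread the event over many more colorings. Let $\mathcal D$ be the event that some Kempe path starting at some $w_j$ contains a pinned edge. By Lemma 8, $\mu_I(\mathcal D)\le e^{-qm/2}$. The procedure below aborts whenever it is about to switch a coloring in $\mathcal D$.

*Two random switchings.* We show that each has a transition matrix with column sums at most $1/2$.

Switching A for $(u,w)$ is used when $N(u,w)\le0.37\Delta$ and $J(u,w)\le0.11\Delta^2$. It applies (A) to a uniformly random unlinked candidate. Every vertex misses at least $\Delta-1$ colors, so the number of options is at least
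$$(0.63\Delta-1)^2-0.11\Delta^2\ge0.28\Delta^2 .$$
A resulting coloring has at most $(0.37\Delta+1)(0.37\Delta+3)\le0.14\Delta^2$ preimages.

Switching B for $(v,w)$ is used when $J(v,w)\ge0.09\Delta^2$ and all but at most ten edges $f\ni w$ have $\ell_f\ge\Delta/3$. Call an edge at $w$ *heavy* if it is the first edge of at least $\Delta/100$ linked candidates. There are at least $0.08\Delta^2/q\ge0.04\Delta$ heavy edges.

Choose uniformly a pair consisting of a heavy edge $wu$ and a new available color, and recolor. There are at least $\Delta^2/100$ options.

If $a$ was the old color, then by (B) the $(a,b)$-path from $v$ now ends at $u$ for at least $\Delta/100$ colors $b$. For each $a$, at most $200$ vertices $u$ have this property. So a resulting coloring has at most $200q$ preimages.

*A batch.* Let $k=\lceil\sqrt q\rceil$, and suppose $N(v,w)\le0.36\Delta$. We perform $k$ switchings of one type. Each switching involves only two colors, so it changes any $N$ by $O(1)$ and any $J$ by $O(q)$. The margins below therefore last through the batch.

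If some $u$, equal to $v$ or adjacent to $w$, has $N(u,w)\le0.36\Delta$ and $J(u,w)\le0.1\Delta^2$, use A for $(u,w)$.

Otherwise $J(v,w)>0.1\Delta^2$. Moreover,
$$\sum_uJ(u,w)\le|X_w|(q-|X_w|)\le\Delta^2,$$
so at most ten neighbors $u$ of $w$ have $N(u,w)\le0.36\Delta$. In this case use B.

There are at most $\Delta+2$ types of batch. So a batch has column sums at most $(\Delta+2)2^{-k}$.

*All the pairs.* Start from $\mu_I$ restricted to the event in the lemma. For $j=1,\dots,m$, run a batch for $(v_j,w_j)$ if currently $N(v_j,w_j)\le0.36\Delta$. Otherwise skip $j$.

A flip changes $X_u$ at only two vertices, so the values $N(v_j,w_j)$ change by at most $2km$ in total. Hence at most $200km/\Delta\le m/2$ indices are skipped.

Sum over the possible sets of skipped indices. The mass that finishes the procedure is at most $2^m\big((\Delta+2)2^{-k}\big)^{m/2}$.

Before each of the at most $km$ switchings, any one coloring carries mass at most $2^m(\Delta+2)/Z(I)$. So the mass that aborts is at most $km\,2^m(\Delta+2)e^{-qm/2}$. The two bounds sum to at most $\exp(-mq^{1/3})$. ∎

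## Appendix A. Proof of Lemma 5

We first state Mizgerd's inequality. Consider the uniform proper vertex colorings of a graph in which some vertices are *marked*.

For a pair of colors $\alpha$, condition on the set of vertices colored from $\alpha$ and on all other colors. Each component of this set then carries an independent uniform sign. Expand $g=\sum_W\hat g_\alpha(W)\chi_W$ in these signs, where $W$ ranges over sets of components.

If $W$ contains a tree with no marked vertex, let $T_W$ be a smallest one, with ties broken by a fixed order, and set $L_\alpha\chi_W=\chi_W/|T_W|$. Otherwise set $L_\alpha\chi_W=0$, and omit $W$ from the sums below. Let $L=\sum_\alpha L_\alpha$.

Lemma 2.2 of [Miz26] states that, with three colors,
$$\|Lg\|^2\ge\mathbf E\sum_{\alpha,W}\frac{|T_W|+2-|\partial T_W|}{2|T_W|^2}\,\hat g_\alpha(W)^2,\tag{12}$$
where $\partial T$ is the edge boundary of $T$.

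Now take the line graph with $q$ colors, and mark the pinned edges. Its unmarked tree components are exactly the paths in $\mathcal P(\sigma)$. Following [Miz26], apply (12) conditionally to each triple $\Gamma$ of colors. Operators for disjoint pairs commute and are positive semidefinite, so
$$\begin{aligned}\|Lg\|^2&\ge\sum_\Gamma\Big\|\sum_{\alpha\subset\Gamma}L_\alpha g\Big\|^2-(q-3)\sum_\alpha\|L_\alpha g\|^2\\&\ge\mathbf E\sum_{\alpha,W}\frac{(q-2)|T_W|+2-|\partial T_W|}{2|T_W|^2}\,\hat g_\alpha(W)^2 .\end{aligned}$$
A tree has $|\partial T|\le(2\Delta-2)|T|-2(|T|-1)$, so the numerator is at least $|T_W|$. Thus $L^2\succeq L/2$. Since $L$ preserves the colors of marked vertices, this also holds under $\mu_I$.

A function in the kernel of $L$ is invariant under all flips in $\mathcal P(\sigma)$. We check that these flips connect the colorings of $I$, by the lifting argument of [LM81].

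Delete an unpinned edge $e$ and use induction. A flip with colors $a,b$ in $I-e$ lifts to $I$ as follows.

- If $\sigma_e\notin\{a,b\}$, use the same flip.
- If $\sigma_e=a$ and $e$ has two neighbors of color $b$, first recolor $e$ with a third color.
- If $\sigma_e=a$ and $e$ has at most one such neighbor, the path is unchanged or is extended by $e$. Flip the resulting path.

The case $\sigma_e=b$ is symmetric. At the end, recolor $e$ to its target color.

So $L$ has spectral gap at least $1/2$, and $\operatorname{Var}g\le2\langle g,Lg\rangle$. Finally, bound $1/|T_W|$ by the sum of $1/|P|$ over the unmarked paths $P\in W$. Conditionally, $\sum_{W\ni P}\hat g_\alpha(W)^2=\frac14\mathbf E(g(\sigma^P)-g(\sigma))^2$, which gives the lemma. ∎

## References

- [AS94] S. Aida and D. Stroock. Moment estimates derived from Poincaré and logarithmic Sobolev inequalities. *Math. Res. Lett.* 1, 1994.
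- [BCDP06] A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.* 232, 2006.
- [BW02] G. Brightwell and P. Winkler. Random colorings of a Cayley tree. In *Contemporary Combinatorics*, 2002.
- [CL26] X. Chen and K. Liu. Spectral gap of down-up walks via trickle-down: a simplified and sharpened analysis. arXiv:2609.19514.
- [CLMM23] Z. Chen, K. Liu, N. Mani and A. Moitra. Strong spatial mixing for colorings on trees and its algorithmic applications. FOCS 2023.
- [CWZZ25] Z. Chen, Y. Wang, C. Zhang and Z. Zhang. Decay of correlation for edge colorings when $q>3\Delta$. ICALP 2025. arXiv:2502.06586.
- [Haq26] A. Haqi. Sampling line-graph colorings with constant extra colors. arXiv:2609.27440.
- [Jon02] J. Jonasson. Uniqueness of uniform random colorings of regular trees. *Statist. Probab. Lett.* 57, 2002.
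- [JS89] M. Jerrum and A. Sinclair. Approximating the permanent. *SIAM J. Comput.* 18, 1989.
- [LM81] M. Las Vergnas and H. Meyniel. Kempe classes and the Hadwiger conjecture. *J. Combin. Theory Ser. B* 31, 1981.
- [Miz26] C. Mizgerd. The Glauber dynamics mixes rapidly on $(\Delta+2)$-colorings. arXiv:2612.51126.
- [Reg23] G. Regts. Absence of zeros implies strong spatial mixing. *Probab. Theory Related Fields*, 2023. arXiv:2111.04809.
- [SS26] S. Shao and K. Shi. Coupling independence implies zero-freeness. arXiv:2610.12456.
- [WZZ24] Y. Wang, C. Zhang and Z. Zhang. Sampling proper colorings on line graphs using $(1+o(1))\Delta$ colors. STOC 2024.
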